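# Degree-free transcendence measures for $e^\beta$, and a Subspace Theorem for values of E-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\beta\ne0$ be algebraic of degree $d$. Since Mahler, the best known exponent in a transcendence measure for $e^\beta$, for polynomials of degree $N$, has been about $4d^2N$. We prove the exponent $\frac92N-1$, whatever $\beta$ is. The same bound holds for every transcendental value of an E-function at an algebraic point, so all these values are $S$-numbers. For E-functions with rational coefficients we prove Schmidt's Subspace Theorem, which gives the optimal exponents.

## 1. Introduction

An *E-function* is a series $\sum c_jz^j/j!$ with algebraic coefficients that satisfies a nonzero linear differential equation over $\overline{\mathbb Q}(z)$, and for which the conjugates of $c_j$ and a common denominator of $c_0,\dots,c_j$ are bounded by $C^{j+1}$.

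For a number field $K\subset\mathbb C$, let $\mathbf E_K$ be the ring of values $f(1)$ of E-functions $f\in K[[z]]$. It contains $f(\beta)$, and in particular $e^\beta$, for $\beta\in K$. Put $\mathbf E=\bigcup_K\mathbf E_K$. Write $d=[K:\mathbb Q]$, and put $D=d$ if $K\subset\mathbb R$ and $D=d/2$ otherwise.

We write $H$ for the naive height of an integer vector, an integer polynomial or an algebraic number. Mahler's exponent $w_N(\xi)$ is the supremum of the $w$ such that $0<|P(\xi)|<H(P)^{-w}$ for infinitely many $P\in\mathbb Z[X]$ of degree at most $N$. A transcendental $\xi$ is an *$S$-number* if $w_N(\xi)=O(N)$. The irrationality exponent of a real irrational number is $\mu=w_1+1$.

### Previous results

Khémira and Voutier [KV] used Hermite–Padé approximants to bound $|e^\beta-\alpha|$ from below. They remark that their bound deteriorates exponentially with the degree. Dependence on the degree is also the main defect of the best asymptotic results.

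* **The exponential.** For $\beta$ of degree $d$, Mahler [Ma] proved $w_N(e^\beta)\le(4d^2-2d)N+2d-1$. Kappe [Ka] proved $\mu(e^\beta)\le4d^2-2d$, which has remained the best general bound. After work of Zheng, Fischler and Rivoal [FR3] lowered the coefficient of $N$, asymptotically, to $2d^2+2d\sqrt{d^2-d}-d$.
* **General E-values.** Fischler and Rivoal [FR1] proved $\mu\le d(m+1)^d$, where $m$ is the order of a differential equation. Adamczewski and Faverjon [AF] proved $w_N\ll N^\tau$, where $\tau$ is the transcendence degree of the function and its derivatives; see also [SS]. They conjectured that every transcendental element of $\mathbf E$ is an $S$-number.
* **Rational coefficients.** Chudnovsky [Ch] announced optimal linear independence measures in $\mathbf E_{\mathbb Q}$, but his zero estimate has a gap (see [FR2]). The special case $\mu=2$ was proved by Zudilin [Zu] under additional hypotheses, and by Fischler and Rivoal [FR2] in general.

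### New results

**Theorem A.** *Let $N\ge1$, $\xi_0,\dots,\xi_N\in\mathbf E$ and $\varepsilon>0$. There is $c>0$ such that every $x\in\mathbb Z^{N+1}$ with $\sum x_j\xi_j\neq0$ satisfies*
$$|x_0\xi_0+\dots+x_N\xi_N|\ge c\,H(x)^{1-\frac92N-\varepsilon}.$$

The exponent depends neither on the number field nor on the differential equations. By Dirichlet's theorem it is optimal up to the factor $9/2$.

**Theorem B.** *Let $L_1,\dots,L_N$ be linearly independent linear forms in $N\ge2$ variables with coefficients in $\mathbf E_{\mathbb Q}$, and let $\varepsilon>0$. The nonzero $x\in\mathbb Z^N$ with*
$$|L_1(x)\cdots L_N(x)|\le H(x)^{-\varepsilon}$$
*lie in finitely many proper subspaces of $\mathbb Q^N$.*

**Corollary C.** (a) *If $\xi_0,\dots,\xi_N\in\mathbf E_{\mathbb Q}$ are linearly independent over $\mathbb Q$, then for nonzero $x\in\mathbb Z^{N+1}$*
$$\Big|\sum x_j\xi_j\Big|\gg_\varepsilon H(x)^{1-\varepsilon}\prod_j\max(1,|x_j|)^{-1}.$$
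(b) *If all $\xi_j$ lie in $\mathbf E_K$, Theorem A also holds with $D(N+1)$ in place of $\frac92N$.*

Taking $\xi_j=\xi^j$ gives the following.

**Corollary D.** *Let $\xi\in\mathbf E_K$ be transcendental and put $\nu_N=\min(\frac92N,\,D(N+1))$. Then $w_N(\xi)\le\nu_N-1$. Thus $\xi$ is an $S$-number, and $w_N(\xi)=N$ if $K=\mathbb Q$. In particular, for $\beta\in K^*$ and all algebraic $\alpha$ of degree at most $N$,*
$$|e^\beta-\alpha|\ge c(\beta,N,\varepsilon)\,H(\alpha)^{-\nu_N-\varepsilon}.$$

This proves the conjecture of [AF] for E-functions. For example, $e+e^{\sqrt2}$ and $J_0(1)$ are $S$-numbers. Also $\mu(e^\beta)\le9/2$ for every real algebraic $\beta\ne0$, whereas Kappe's bound is already $30$ for cubic $\beta$.

We do not reach the conjectured value $\mu(e^\beta)=2$ for irrational $\beta$. Our proofs give no effective constants. They keep $\beta$ fixed, so they do not improve Mahler's bound for the distance from $e^b$ to the nearest integer as $b\to\infty$.

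### The method

We rescale $z$ so that truncated E-functions have negligible height while $z-1$ has large height. This replaces the usual zero estimates by an arithmetic one (Lemma 5), which extends to a Roth lemma in many variables (Lemma 7). The law of large numbers then handles all conjugates at no cost in the exponent, as in Roth [Ro] and Faltings–Wüstholz [FW].

We also borrow Shidlovskii's determinant argument [Sh], the treatment of moving targets by Steinmetz [St] and Ru–Vojta [RV], and the filtrations of Corvaja–Zannier [CZ]. The extra variables of §3 play the role of Chudnovsky's graded Padé approximants.

Two results on E-functions are quoted.

* André [An]: every E-function is annihilated by a differential operator over $\overline{\mathbb Q}(z)$ whose only singularities are $0$ and $\infty$.
* Beukers [Be, Prop. 4.1]: if an E-function $f$ vanishes at $1$, then $f/(z-1)$ is an E-function. Hence all Galois conjugates of $f$ vanish at $1$. This is used only for Corollary C(b).

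We argue with infinite sequences and suppress their index. The symbols $O$, $o$ and $\ll$ refer to the sequence, and "fixed" means independent of the index.

## 2. A twisted height

For an integer $n\ge2$ put
$$\rho_n=\prod_{p\le n}p^{1/(p-1)},\qquad \Pi_n(j)=\prod_{p\le n}p^{\lfloor j/(p-1)\rfloor},\qquad a=\log\rho_n,\qquad b=na.$$
By Mertens' theorem, $a=\log n+O(1)$. So $n=o(b)$, and the ratio of consecutive values of $b$ tends to $1$. We have
$$4^{-n}\rho_n^j\le\Pi_n(j)\le\rho_n^j,\qquad \Pi_n(i)\Pi_n(j)\mid\Pi_n(i+j),\qquad j!\mid\Pi_n(j)\ \text{ for } j\le n.$$
Hence the elements $z^{\langle j\rangle}=z^j/\Pi_n(j)$ form a $\mathbb Z$-basis of a ring $\Lambda_n\supset\mathbb Z[z]$.

Let $Q$ be a polynomial in variables $z_1,\dots,z_m$, each with its own integer $n_i$, and possibly in other variables. Let $\tilde Q$ result from the substitution $z_i\mapsto\rho_{n_i}z_i$. Write $\|Q\|$ for the sum of the absolute values of the coefficients of $\tilde Q$, and $M(Q)$ for its Mahler measure. The norm is submultiplicative, and $1\le\|z^{\langle j\rangle}\|\le4^n$. In particular $\|Q\|$ bounds the coordinates of $Q$ with respect to the $z^{\langle j\rangle}$.

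If $Q\ne0$ has rational coefficients, let $|Q|_p$ be the $p$-adic Gauss norm of $\tilde Q$. Here $|\rho_n|_p=p^{-1/(p-1)}$ for $p\le n$, and $|\rho_n|_p=1$ otherwise. Put
$$h(Q)=\log M(Q)+\sum_p\log|Q|_p,\qquad h^+(Q)=\log\|Q\|+\sum_p\log|Q|_p.$$
Both are invariant under rational scaling, and
$$h(Q_1Q_2)=h(Q_1)+h(Q_2),\qquad 0\le h(Q)\le h^+(Q)\le h(Q)+\sum_T\deg_TQ, \tag{1}$$
where $T$ runs over the variables. Positivity follows from the product formula, applied to the lexicographically leading coefficient. The other assertions are Gauss's lemma and the standard properties of the Mahler measure. Since $h(z-1)=a$, we get
$$a\cdot\operatorname{ord}_{z=1}Q\le\log\|Q\|\qquad(0\neq Q\in\Lambda_n). \tag{2}$$

As $n\to\infty$, call a sequence $Q\in\Lambda_n$ *negligible* if $\deg Q=O(n)$ and $\|Q\|\le e^{o(b)}$. Negligible sequences form a ring which contains $\mathbb Z[z]$ and is stable under $z\,d/dz$.

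Let $g\in\mathbb Q[[z]]$ be an E-function and $g^{[n]}$ its truncation to degree $<n$. By definition there is a positive integer $q_n\le e^{O(n)}$ with
$$q_ng^{[n]}\in\Lambda_n,\qquad\|g^{[n]}\|\le e^{O(n)},\qquad|g-g^{[n]}|\le e^{-b+O(n)}\ \text{ on }|z|\le2. \tag{3}$$

**Lemma 1.** *Let $\mathcal S,\mathcal S'$ be finite sets of integer vectors with entries bounded by $B\geq1$, spanning $\mathbb Q$-spaces $V,V'$. Put $\Delta=\dim V+\dim V'$ and suppose $\dim(V\cap V')\ge\theta\Delta>0$. Then some nonzero vector is an integer combination of $\mathcal S$ and also of $\mathcal S'$, with the absolute values of the coefficients summing to at most $\Delta(\Delta B)^{1/\theta}$.*

*Proof.* Choose bases inside $\mathcal S$ and $\mathcal S'$. Equating a combination of the first to a combination of the second gives a system in $\Delta$ unknowns of rank at most $(1-\theta)\Delta$. Apply Siegel's lemma. ∎

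**Lemma 2.** *Let $F\in\mathbb Z[S_1,\dots,S_k,T]$ have length $L$, with $F(0,0)=0$ and $\partial_TF(0,0)=c\ne0$. The power series $T(S)$ with $T(0)=0$ and $F(S,T(S))=0$ satisfies $T(c^2S)\in\mathbb Z[[S]]$. It converges, with $|T|\le1$, for $|S_i|\le(4L)^{-2}$.*

*Proof.* The polynomial $c^{-2}F(c^2S,cT)$ has integer coefficients and $T$-derivative $1$ at the origin. This gives integrality. For the rest, compare $F$ with $cT$ on $|T|=(4L)^{-1}$ by Rouché's theorem. ∎

## 3. E-values as first integrals

Fix finitely many numbers $\xi\in\mathbf E_K$. By André's theorem, the corresponding E-functions are coordinates of a vector of E-functions in $K[[z]]$ solving a linear system over $\overline{\mathbb Q}[z,1/z]$. Apply a $K$-linear projection $\overline{\mathbb Q}\to K$ to the system, then expand in a $\mathbb Q$-basis of $K$. We obtain a column $\mathbf g=(g_i)$ of E-functions in $\mathbb Q[[z]]$ with
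$$\mathbf g'=\Omega\mathbf g,\qquad\Omega\text{ a matrix over }\mathbb Q[z,1/z],$$
such that each $\xi$ is a $K$-linear combination of the $g_i(1)$.

Put $t=z-1$, and let $\Psi$ be the matrix with $\Psi'=-\Psi\Omega$ and $\Psi(1)=I$. Its entries lie in $\mathbb Q[[t]]$ and converge for $|t|<1$. Moreover
$$\Psi(z)\,\mathbf g(z)=\mathbf g(1). \tag{4}$$
By the differential equation, there is a fixed integer $c$ such that the coefficient of $t^j$ in $\Psi$ has denominator dividing $c^jj!$, hence dividing $(cj)!$. The series with this last property form a ring. Let $\mathcal D\subset\mathbb Q((t))$ be the $\mathbb Q(z)$-algebra generated by the entries of $\Psi$.

**Lemma 3.** *There are $y_0,\dots,y_l\in\mathcal D\cap\mathbb Q[[t]]$, convergent for $|t|<1$ and generating the fraction field of $\mathcal D$ over $\mathbb Q(z)$, and an integer $c\geq1$, with the following properties. Write $y=(y_1,\dots,y_l)$ and $Y=(Y_1,\dots,Y_l)$.*

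1. *The series $y_1,\dots,y_l$ vanish at $t=0$ and are algebraically independent over $\mathbb Q(z)$. The minimal polynomial of $y_0$ over $\mathbb Q(z,y)$ is given by some $G\in\mathbb Z[z,Y_0,Y]$, monic in $Y_0$.*
2. *The coefficient of $t^j$ in each $y_i$ has denominator dividing $(cj)!$.*
3. *There is a convergent series $\Upsilon(t,Y)$ with $G(z,\Upsilon,Y)=0$, $\Upsilon(t,y)=y_0$ and $\Upsilon(ct,cY)\in\mathbb Z[[t,Y]]$.*

*Proof.* Choose a transcendence basis $\psi_1,\dots,\psi_l$ among the entries of $\Psi$. Choose a primitive element $y_0\in\mathbb Z[z,\Psi]$ whose minimal polynomial $G_0\in\mathbb Z[z,Y_0,Y]$ over $\mathbb Q(z,\psi)$ is monic in $Y_0$. Let $e$ be the order of $\partial_{Y_0}G_0(z,y_0,\psi)$ at $t=0$. Let $\pi_0,\pi_1,\dots,\pi_l$ be the Taylor polynomials of degree $2e+2$ of $y_0,\psi_1,\dots,\psi_l$.

For $i\geq1$ define $y_i$ by $\psi_i=\pi_i+t^{2e+2}y_i$. Let $G$ result from $G_0$ by the substitution $Y_i\mapsto\pi_i+t^{2e+2}Y_i$. Taylor's formula gives
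$$G(z,\pi_0+t^{e+1}T,Y)=t^{2e+1}\big(\gamma T+tF(t,Y,T)\big),$$
with $\gamma\in\mathbb Q^*$ and $F$ a polynomial. Solve for $T(t,Y)$ by Lemma 2 and put $\Upsilon=\pi_0+t^{e+1}T$. By uniqueness, $\Upsilon(t,y)=y_0$. Finally multiply $y_0$ and $\Upsilon$ by an integer to clear the denominators of $G$ and $\pi_0$, and enlarge $c$. ∎

A polynomial that is irreducible over $\mathbb Q$ and has a nonsingular zero over $\mathbb Q((t))$ is absolutely irreducible, since that zero lies on all its conjugate components. In particular $G$ is absolutely irreducible.

Put $\mathcal A=\mathbb Q[z,Y_0,Y]/(G)$. Write $P^\flat=P(z,y_0,y)$; this embeds $\mathcal A$ in $\mathcal D$. Give $z$ weight $0$, give $Y_1,\dots,Y_l$ weight $1$, and give $Y_0$ weight $\deg G$. Reduction modulo $G$ does not raise the weight. Call a monomial in $Y_0,Y$ *reduced* if its $Y_0$-degree is less than that of $G$. Let $\mathcal A_s$ be the free $\mathbb Q[z]$-module on the reduced monomials of weight at most $s$. Then
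$$\mathcal A_s\mathcal A_{s'}\subset\mathcal A_{s+s'},\qquad\operatorname{rk}\mathcal A_s\sim\text{const}\cdot s^l\quad(s\to\infty).$$

Clear denominators in (4). We obtain a nonzero $\chi\in\mathbb Z[z,y_0,y]$ and, for each of our numbers $\xi$, an expression
$$\Xi=\sum_iP_i(z,Y_0,Y)\,g_i(z),\qquad P_i\in\mathcal O_K[z,Y_0,Y],\qquad\text{with}\quad\Xi^\flat=\chi\,\xi. \tag{5}$$
Let $c_0$ bound the weights of all the $P_i$. Let $\Xi^{[n]}$ result from replacing each $g_i$ by $q_ng_i^{[n]}$, with a common $q_n$. By (3), $\Xi^{[n]}$ has coefficients in $\mathcal O_K\otimes\Lambda_n$, and all its conjugates have norm at most $e^{O(n)}$.

For the next lemma let $U=(U_1,\dots,U_k)$, and let $\Gamma\in\mathbb Q[U_0,U]$ be absolutely irreducible and monic in $U_0$. The trivial case $k=0$, $\Gamma=U_0$ is allowed. The ring
$$\mathcal B=\mathbb C[z,Y_0,Y,U_0,U]/(G,\Gamma)$$
is a domain, free of finite rank over $\mathbb C[z,Y,U]$. Let $\operatorname{ord}_0P$ be the largest $j$ with $P\in z^j\mathcal B$.

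**Lemma 4.** *Let $\Theta$ be a complex polynomial in $z,Y_0,Y,U_0,U$ and the $g_i(z)$ that does not vanish identically on $\{G=\Gamma=0\}$. There is an integer $e$, depending only on $\mathbf g$, $G$ and a bound for the degrees of $\Theta$ and $\Gamma$, with the following property. If $n>e$ and $\Theta_n\in\mathcal B$ is congruent to $\Theta$ modulo $z^n$, then*
$$\operatorname{ord}_0(\Theta_nP)\le\operatorname{ord}_0P+e\qquad(P\in\mathcal B).$$

*Proof.* Let $\operatorname{Nm}\Theta$ be the determinant of multiplication by $\Theta$. It is the product of the values of $\Theta$ over a point $(z,Y,U)$. If it were zero, $\Theta$ would vanish on an open piece of one sheet, hence on the whole irreducible variety. So $\operatorname{Nm}\Theta\neq0$.

This norm is a polynomial in $Y,U$ whose coefficients lie in a finite-dimensional space of power series, determined by the degree bound. The nonzero elements of that space have order at most some $e$ at $0$. Hence $\operatorname{ord}_0\operatorname{Nm}\Theta_n\le e$. Since $\Theta_n$ divides $\operatorname{Nm}\Theta_n$ in $\mathcal B$, the lemma follows. ∎

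## 4. An arithmetic zero estimate

**Lemma 5.** *Fix finitely many $\phi_j\in\mathcal D$ and an integer $k$. Let*
$$F=\sum_{i=1}^ku_i\sum_jQ_{ij}\phi_j\ne0,$$
*where the $Q_{ij}$ are negligible and the $u_i$ are arbitrary sequences of rational numbers. Then $\operatorname{ord}_{z=1}F\le o(n)$.*

*Proof.* Let $\mathcal M\subset\mathbb Q[[t]]$ be the $\mathbb Q[z,1/z]$-module generated by the monomials of bounded degree in the entries of $\Psi$. It is free of finite rank and stable under $d/dz$. After multiplying $F$ by a fixed polynomial, we may assume that the $\phi_j$ form a basis of such a module. Choose integers $c,e\geq1$ so that $\partial=cz^e\,d/dz$ maps each $\phi_j$ into $\sum\mathbb Z[z]\phi_i$. Then $\partial$ preserves the property of having negligible coordinates.

Suppose first that $k=1$; we may take $u_1=1$. Let $V$ be the $\mathbb Q(z)$-span of $F,\partial F,\dots$, and let $r=\dim V$. The module $\mathcal M\cap V$ is stable under $d/dz$. A column $\psi$ of basis elements of it therefore solves a linear system regular at $1$, so $\psi(1)\ne0$.

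Write $(\partial^iF)_{i<r}=T\psi$, with $T$ a matrix over $\mathbb Q[z,1/z]$. Cramer's rule gives
$$\operatorname{ord}_{z=1}\det T\ge\operatorname{ord}_{z=1}F-r.$$
The matrix of coordinates of $F,\dots,\partial^{r-1}F$ in the basis $(\phi_j)$ has a nonzero $r\times r$ minor. This minor is negligible, and it is divisible by $\det T$ in $\mathbb Q[z,1/z]$. By (2) its order at $1$ is $o(b)/a=o(n)$, as required.

In general put $F_i=\sum_jQ_{ij}\phi_j$. Discarding some $F_i$ and changing the $u_i$, we may assume the $F_i$ linearly independent over $\mathbb Q$. Their Wronskian $\det(\partial^jF_i)$ is then nonzero, and its order at $1$ is at least $\operatorname{ord}_{z=1}F-k$. It is a combination, with negligible coefficients, of products of at most $k$ of the $\phi_j$. The first case applies to it. ∎

## 5. Proof of Theorem B and Corollary C

In this section, §3 is applied with $K=\mathbb Q$.

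**Proposition 6.** *Fix linear forms $L_1,\dots,L_k$ in $N$ variables over $\mathbf E_{\mathbb Q}$, and real numbers $c_1,\dots,c_k$. Suppose there are sequences $H\to\infty$, $B\in\mathbb Z^{N\times k}$ and $u\in\mathbb Z^k$ such that:*

1. *the entries of $B$ are bounded by $H^{o(1)}$, and those of $u$ by $H^{1+o(1)}$;*
2. *the forms $L_j\circ B$ are linearly independent;*
3. *along no subsequence does $u$ satisfy a nontrivial linear relation with integer coefficients bounded by $H^{o(1)}$;*
4. *$|L_j(Bu)|\le H^{c_j+o(1)}$ for all $j$.*

*Then $c_1+\dots+c_k\ge0$.*

*Proof.* Put $c_*=\min c_j$, and fix $\omega>\max(1,c_1,\dots,c_k)-c_*$. Choose $n$ with $b\sim\omega\log H$. Put $\tau_j=(c_j-c_*)/\omega\in[0,1)$ and let $\bar\tau$ be the mean of the $\tau_j$. Fix $\varepsilon>0$ so small that $\delta=\bar\tau+2\varepsilon<1$. Fix $s$ with $\operatorname{rk}\mathcal A_{s-c_0}\ge(1-\varepsilon)\operatorname{rk}\mathcal A_s$.

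Let $X=(X_1,\dots,X_k)$ be variables. Let $\mathcal L_j$ be the form $L_j(BX)$ with each coefficient $\xi$ of $L_j$ replaced by $\Xi^{[n]}$. Put
$$\mathcal M=\bigoplus_{i=1}^k\mathcal A_sX_i,\qquad R=\operatorname{rk}\mathcal M,\qquad\mathcal I=z^n\mathcal M+\sum_jz^{\lfloor\tau_jn\rfloor}\mathcal A_{s-c_0}\mathcal L_j .$$

Let $\Theta$ be the determinant of the untruncated forms. By (5), $\Theta^\flat=\chi^k\det(L_j\circ B)\ne0$. Lemma 4 and Cramer's rule give
$$\operatorname{ord}_0\sum_jP_j\mathcal L_j\le\min_j\operatorname{ord}_0P_j+e,$$
with $e$ fixed. So the image of $\sum\mathcal A_{s-c_0}\mathcal L_j$ in $\mathcal M/z^n\mathcal M$ has dimension at least $(n-e)(1-\varepsilon)R$. Inserting the factors $z^{\lfloor\tau_jn\rfloor}$ loses at most $\bar\tau nR$ dimensions. Hence
$$\dim\mathcal M/\mathcal I\le(\bar\tau+\varepsilon)nR+O(1).$$

Let $V\subset\mathcal M$ be spanned by the $z^{\langle p\rangle}\mathfrak mX_i$ with $p<\delta n$. Here and below $\mathfrak m$ runs over the reduced monomials of the appropriate weight. Then $\dim(V\cap\mathcal I)\gg n$. Reducing the coefficients of the $\mathcal L_j$ modulo $z^n$ shows that $V\cap\mathcal I$ lies in the span of the $O(n)$ elements
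$$z^{\langle p\rangle}\mathfrak mX_i\quad(n\le p<3n),\qquad z^{\langle p\rangle}\mathfrak m\mathcal L_j\quad(\lfloor\tau_jn\rfloor\le p<n). \tag{6}$$
These have integer coordinates of size $e^{o(b)}$ in the basis $z^{\langle p\rangle}\mathfrak mX_i$. Lemma 1 gives a nonzero $P\in V$ with negligible coefficients, which is also a combination of the elements (6) with coefficients of size $e^{o(b)}$.

Let $F$ be the value of $P^\flat$ at $X=u$. The series $\mathfrak m^\flat$ are linearly independent over $\mathbb Q(z)$, so hypothesis 3 shows that $F\ne0$ for large $H$. By Lemma 5, the first nonzero Taylor coefficient $\gamma$ of $F$ at $z=1$ has index $j=o(n)$. Its denominator divides $\Pi_n(\lceil\delta n\rceil)\,(cj)!$, so
$$|\gamma|\ge H^{-\omega\delta-o(1)}.$$

On $|t|\le\frac12$, the representation by (6), together with (3) and (5), gives
$$|F|\le e^{o(b)}\Big(He^{-b}+\max_je^{-\tau_jb}H^{c_j}\Big)\le H^{c_*+o(1)}.$$
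By Cauchy's inequality the same bound holds for $|\gamma|$. Thus $0\le c_*+\omega\delta=\frac1k\sum c_j+2\omega\varepsilon$. Let $\varepsilon\to0$. ∎

**Proof of Theorem B.** Suppose the theorem fails. Then there is a sequence of solutions $x$ with only finitely many terms in each proper subspace. Put $H=H(x)$, which tends to infinity. After passing to a subsequence and renumbering, there are real numbers $c_1\le\dots\le c_N$ with $\sum c_j<0$ and $|L_j(x)|\le H^{c_j}$.

For a subspace $S\subset\mathbb Q^N$, let $J(S)$ be the set of $j$ such that $L_j|_S$ is not a real linear combination of $L_1|_S,\dots,L_{j-1}|_S$. Then $|J(S)|=\dim S$, and $J(S)$ increases with $S$. Put $c(S)=\sum_{j\in J(S)}c_j$. Among the subspaces maximizing $c$, fix one, $T$, of maximal dimension. Since $c(T)\ge0>c(\mathbb Q^N)$, it is proper, and we may assume $x\notin T$.

Let $k\geq1$ be minimal such that, along a subsequence, $x\in S:=T+B\mathbb Q^k$ for integer matrices $B$ with entries bounded by $H^{o(1)}$. The columns of $B$ are independent modulo $T$. By Cramer's rule, $qx\equiv Bu\pmod T$ for a positive integer $q\le H^{o(1)}$ and an integer vector $u$ of size at most $H^{1+o(1)}$. Minimality of $k$ gives hypothesis 3 of Proposition 6. We may assume $J(S)$ constant.

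For $j\in J(S)\setminus J(T)$, subtract from $L_j$ a combination of $L_1,\dots,L_{j-1}$ so that the result vanishes on $T$. This can be done over the fraction field of $\mathbf E_{\mathbb Q}$. Clearing denominators gives $k$ fixed forms $L_j'$ over $\mathbf E_{\mathbb Q}$. They are independent on $S/T$, and $|L_j'(Bu)|\le H^{c_j+o(1)}$. Proposition 6 gives $c(S)\ge c(T)$. This contradicts the choice of $T$. ∎

**Proof of Corollary C.** Put $\ell(x)=\sum x_j\xi_j$.

(a) We prove the inequality on each rational subspace $S$, by induction on $k=\dim S$. It is clear for $k=1$. For $k\ge2$, fix $i$ and consider the nonzero $x\in S$ with $|x_i|=H(x)$. Complete $X_i$ to a basis $(X_j)_{j\in J}$ of the dual of $S$. Since $\ell$ vanishes at no nonzero rational point, the forms $\ell$ and $X_j$ ($j\in J\setminus\{i\}$) are independent on $S$. Theorem B gives the inequality outside finitely many proper subspaces of $S$, and induction handles those.

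(b) Suppose that infinitely many primitive $x$ satisfy $0<|\ell(x)|\le H(x)^{1-\nu}$, with $\nu>D(N+1)$. Let $Z\subset\mathbb P^N$ be an irreducible component of their Zariski closure, of dimension $k\ge1$. The solutions in $Z$ are dense, so $Z$ is defined over $\mathbb Q$.

Write $\xi_j=f_j(1)$ with $f_j\in K[[z]]$, and put $F=\prod_\sigma\sum_jf_j^\sigma(1)X_j$, where $\sigma$ runs over the embeddings of $K$. This form has coefficients in $\mathbf E_{\mathbb Q}$. It is nonzero at the solutions, by Beukers' result. Using the complex conjugate factor when $K\not\subset\mathbb R$, we get $|F(x)|\ll H(x)^{d-\nu d/D}$.

Let $R_r$ be the degree $r$ part of the real coordinate ring of $Z$. Choose a basis of $R_r$ adapted to the filtration $F^\kappa R_{r-d\kappa}$, consisting of elements $F^\kappa\cdot(\text{monomial})$. The sum of the exponents $\kappa$ is
$$\sum_{\kappa\ge1}\dim R_{r-d\kappa}\sim\frac{r\dim R_r}{d(k+1)}.$$
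Since $\nu>D(k+1)$, for large $r$ the product of the basis elements at $x$ is bounded by a negative power of $H(x)$. These elements are independent linear forms over $\mathbf E_{\mathbb Q}$ in a monomial basis of $R_r$. By Theorem B the solutions are not dense in $Z$, a contradiction. ∎

## 6. A Roth lemma

Call a sequence of pairs $(n,u)$, with $n\to\infty$ and $u\in\mathbb Q^k$, *generic* if along no subsequence $u$ is a zero of nonzero integer polynomials of bounded degree and norm at most $e^{o(b)}$.

Fix $m$, and take $m$ generic sequences $(n_i,u^{(i)})$. Let $a_i,b_i$ be the corresponding values of $a,b$, and assume
$$b_i=o(a_{i+1})\qquad(1\le i<m). \tag{7}$$
We use $m$ blocks of variables $(z_i,Y^{(i)},U^{(i)})$, with $l$ variables in $Y^{(i)}$ and $k$ in $U^{(i)}$. Let $y_{<n}$ be the truncation of $y$ to degree $<n$ in $t$. Introduce the local coordinates
$$t_i=z_i-1,\qquad\eta^{(i)}=Y^{(i)}-y_{<n_i}(t_i),\qquad\zeta^{(i)}=U^{(i)}-u^{(i)} .$$
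Assign the *cost* $a_i$ to $z_i$ and $t_i$, and the cost $b_i$ to every other variable and local coordinate of block $i$. For a nonzero power series $Q$ in the local coordinates, let $v(Q)$ be the least total cost of a monomial occurring in it. This is a valuation. For a polynomial $Q$ in the original variables put
$$\deg^*Q=\sum_T\operatorname{cost}(T)\deg_TQ.$$

**Lemma 7.** *Along no subsequence are there nonzero polynomials $Q$ over $\mathbb Q$ with*
$$v(Q)>0,\qquad\deg^*Q=O(v(Q)),\qquad h(Q)=o(v(Q)).$$

*Proof.* Take a counterexample in which the set of occurring variables is constant and as small as possible.

Say $\deg^*Q\le Cv(Q)$ and $h(Q)\le\epsilon v(Q)$, with $0<\epsilon\to0$. The function $2v-\deg^*/C-h/\epsilon$ is additive on products and nonnegative at $Q$. It is therefore nonnegative at some irreducible factor. Since $h\ge0$, that factor is again a counterexample. So we may assume $Q$ irreducible.

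Note that $v(Q)\gg\operatorname{cost}(T)$ for every occurring variable $T$. Let $i$ be the first block that occurs. Passing to a subsequence, we are in one of two cases.

*Case 1: $v(Q)=O(b_i)$.* By (7), only block $i$ occurs, and we drop the index. If only $z$ occurs, then $Q$ is proportional to $z-1$ and $h(Q)=v(Q)$, a contradiction.

Otherwise $v(Q)\asymp b$. Then $Q$ has bounded degree in $Y,U$ and degree $O(n)$ in $z$. Scale $Q$ so that $1/p<|Q|_p\le1$ for all $p$; this forces $|Q|_p=1$ for $p>n$. Its coefficients as a polynomial in $Y,U$ now lie in $\Lambda_n$. By (1), $\log\|Q\|\le h(Q)+O(n)$, so they are negligible.

Genericity gives $Q(z,Y,u)\ne0$ for all late terms, and so $F=Q(z,y,u)\ne0$. We obtain $F$ by substituting $\zeta=0$ and $\eta=O(t^n)$. Hence $\operatorname{ord}_{z=1}F\ge v(Q)/a\gg n$. This contradicts Lemma 5.

*Case 2: $b_i=o(v(Q))$.* Let $Q'\ne0$ be the partial derivative of $Q$ with respect to an occurring variable of block $i$. Eventually
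$$v(Q')\ge v(Q)-b_i\ge V:=v(Q)/2.$$
The sum of the partial degrees of $Q$ is at most $\deg^*Q/a_1=o(V)$. Differentiation raises $h^+$ by at most the logarithm of a partial degree. So (1) shows that $h^+(Q)$ and $h^+(Q')$ are $o(V)$.

Let $T$ be an occurring variable of largest cost $\omega$. Put
$$R=\operatorname{Res}_T(Q,Q'),\qquad\Delta=\deg_TQ+\deg_TQ'.$$
Since $Q$ is irreducible and does not divide $Q'$, we have $R\ne0$. The Sylvester determinant gives
$$\deg^*R=O(\Delta V),\qquad h(R)=o(\Delta V).$$

Let $T'$ be the local coordinate corresponding to $T$. It differs from $T$ by a translation, which does not change $R$. The other occurring variables are expressed without $T'$, because if $T=z_j$ then no variable of $Y^{(j)}$ occurs. So the coefficients of $T'^{\,p}$ in $Q$ and $Q'$ have valuation at least $\max(0,V-p\omega)$. The same then holds for the column of the Sylvester matrix indexed by $T'^{\,p}$, for $0\le p<\Delta$.

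Now $\Delta\omega\le C'V$ for a constant $C'\ge1$. The columns with $p\le\Delta/(2C')$ have valuation at least $V/2$, whence $v(R)\ge\Delta V/(4C')$. Thus $R$ is a counterexample in fewer variables, a contradiction. ∎

## 7. Proof of Theorem A

Choose $K$ with all $\xi_j\in\mathbf E_K$. Let $\Xi_j$ correspond to $\xi_j$ as in (5), and put $\ell(x)=\sum x_j\xi_j$. It suffices to rule out a sequence of primitive integer vectors $x$ with
$$H=H(x)\to\infty,\qquad0<|\ell(x)|\le H^{1-\nu},\qquad\nu>\tfrac92N\ \text{ fixed}.$$
We may assume $x_0=H$. Choose $n$ with $b\sim\nu\log H$. Put $\delta=2/(9N)$ and fix $\varepsilon>0$ with
$$\delta>1/\nu+10\varepsilon. \tag{8}$$

### Step 1. A variety of small height through $x$

Call a sequence of integer polynomials *small* if it has bounded degree and coefficients bounded by $H^{o(1)}$. After passing to a subsequence and renumbering, we can find $k\geq1$, rational numbers $u_0$ of height $H^{O(1)}$, and small polynomials $\Gamma,A_0,\dots,A_N\in\mathbb Z[U_0,U]$ with the following properties.

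* The point $u=(x_1/x_0,\dots,x_k/x_0)$ is generic in the sense of §6.
* The polynomial $\Gamma$ is monic in $U_0$ and absolutely irreducible, and $\Gamma(u_0,u)=0\ne\partial_{U_0}\Gamma(u_0,u)$.
* For some $\lambda\in\mathbb Q^*$ we have $x_j=\lambda A_j(u_0,u)$ for all $j$.

To see this, first pass to a subsequence on which each subfamily of the $x_j/x_0$ is either generic or, along the whole sequence, a zero of nonzero small polynomials. Form the ultrapower of $\mathbb Q$ along a nonprincipal ultrafilter. Let $\mathcal O$ be the subring of classes of small integer sequences, and $\mathbb F$ its fraction field.

Choose a transcendence basis $u$ of $\mathbb F(x_1/x_0,\dots,x_N/x_0)$ over $\mathbb F$ among these generators. It is generic by the first reduction. Choose a primitive element $u_0\in\mathcal O[x_1/x_0,\dots,x_N/x_0]$ over $\mathbb F(u)$ whose monic minimal polynomial $\Gamma$ has coefficients in $\mathcal O[u]$. Write $x_j/x_0=A_j(u_0,u)/A_0(u_0,u)$ with $A_j$ over $\mathcal O$.

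These finitely many equations and inequations hold termwise on a set in the ultrafilter. So does the irreducibility of $\Gamma$ over $\mathbb Q$, because factors of small polynomials are small. Restrict to that set. Absolute irreducibility follows from the nonsingular rational zero. If $k=0$, then $u_0$ and hence the primitive vector $x$ would be small, which is absurd.

Lemma 2 now gives a series $U_0(\zeta)$ with $U_0(0)=u_0$ and $\Gamma(U_0(\zeta),u+\zeta)=0$. Put
$$X_j(\zeta)=\lambda A_j(U_0(\zeta),u+\zeta),$$
so that $X(0)=x$. All the data have height $H^{O(1)}$. By Lemma 2 and the Schwarz lemma, there are a fixed $C$ and positive integers $q\le H^C$ with
$$X_j(q\zeta)\in\mathbb Z[[\zeta]],\qquad|X_j(\zeta)-x_j|\le e^{-b}\ \text{ for }|\zeta|\le H^{-C}. \tag{9}$$

### Step 2. The filtration attached to one solution

We work in the ring $\mathcal B$ of Lemma 4, with degrees in $z$ measured after reduction modulo $G$ and $\Gamma$. Put
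$$\mathcal L=\sum_j\Xi_j^{[n]}A_j.$$
The untruncated sum takes the value $\chi\,\ell(x)/\lambda\not\equiv0$ at $(z,y_0,y,u_0,u)$. By Lemma 4 there is a fixed $e$ such that
$$\operatorname{ord}_0(\mathcal L^\kappa P)\le\operatorname{ord}_0P+e\kappa. \tag{10}$$

Fix an integer $s>c_0$ with $(1-c_0/s)^l>1-\varepsilon$. In the rest of this step $n$ is large, and $r$ is an integer that is large in terms of $x$. Let $R_r$ be the $\mathbb Q$-span in $\mathcal B$ of the monomials $A^\alpha$ of degree $r$ in $A_0,\dots,A_N$. For $0\le\kappa\le r$ put
$$\mathcal M_\kappa=K\otimes\mathcal A_{sr-c_0\kappa}\otimes R_{r-\kappa}.$$
This is a free $K[z]$-module, on which $\operatorname{ord}_0$ is the $z$-adic order. We have $\mathcal L^\kappa\mathcal M_\kappa\subset\mathcal M_0$. The Hilbert function $\dim R_r$ is eventually a polynomial of degree at most $N$. Therefore
$$\operatorname{rk}\mathcal M_\kappa\ge(1-N\kappa/r-2\varepsilon)\operatorname{rk}\mathcal M_0. \tag{11}$$

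A *generator* is an element
$$z^{\langle j\rangle}\mathcal L^\kappa\,\mathfrak m\,A^\alpha,\qquad0\le j<3nr,\quad0\le\kappa\le r,\quad|\alpha|=r-\kappa,$$
where $\mathfrak m$ is a reduced monomial of weight at most $sr-c_0\kappa$. Its *index* is $(j+n\kappa)/(nr)$. It is *basic* if $\kappa=0$ and $j<\delta nr$.

Let $V$ be the $\mathbb Q$-span of the basic generators. Then $\dim V=\lceil\delta nr\rceil\operatorname{rk}\mathcal M_0$. Put $V_K=K\otimes V$. Let $\mathcal F^\tau$ be the $K$-span of the generators of index at least $\tau$. A generator has degree at most $j+n\kappa+O(r)<5nr$ in $z$, so
$$\dim_K\mathcal F^0\le(5/\delta)\dim V. \tag{12}$$

**Claim.** *For $0\le\tau\le3\delta$,*
$$\dim_K(V_K\cap\mathcal F^\tau)\ge\Big(1-\frac{N\tau^2}{2\delta}-\frac{3\varepsilon}\delta\Big)\dim V.$$

*Proof.* Put $J=\lceil\tau nr\rceil$ and
$$\mathcal I=\sum_{\kappa=0}^rz^{\max(0,J-n\kappa)}\mathcal L^\kappa\mathcal M_\kappa\ \supset\ z^J\mathcal M_0.$$
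Let $\mathcal I_j$ be the image of $\mathcal I\cap z^j\mathcal M_0$ in $z^j\mathcal M_0/z^{j+1}\mathcal M_0$. Then $\dim\mathcal M_0/\mathcal I=\sum_{j<J}\operatorname{codim}\mathcal I_j$.

By (10), the submodule $\mathcal L^\kappa\mathcal M_\kappa\subset\mathcal M_0$ has the rank of $\mathcal M_\kappa$, and its elementary divisors vanish to order at most $er$ at $z=0$. Hence $\dim\mathcal I_j\ge\operatorname{rk}\mathcal M_\kappa$ whenever $j\ge er+\max(0,J-n\kappa)$.

For $er\le j<J$ take $\kappa=\lceil(J-j+er)/n\rceil$. This is at most $r$, since $\tau\le2/3$. By (11),
$$\frac{\dim\mathcal M_0/\mathcal I}{\operatorname{rk}\mathcal M_0}\le er+\sum_{j<J}\Big(\frac{N(J-j)}{nr}+\frac{Ne}n+\frac Nr+2\varepsilon\Big)\le nr\Big(\frac{N\tau^2}2+3\varepsilon\Big).$$

It remains to check that $V_K\cap\mathcal I\subset\mathcal F^\tau$. Write an element of $V_K\cap\mathcal I$ as a combination of terms $z^j\mathcal L^\kappa\mathfrak mA^\alpha$ with $j+n\kappa\ge J$. The terms with $j<J$ lie in $\mathcal F^\tau$ and have degree less than $3nr$. The sum of the other terms therefore also has degree less than $3nr$, and it lies in $z^J\mathcal M_0$. So it lies in $\mathcal F^\tau$ too. ∎

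Choose a basis of $V_K$ adapted to this filtration. Give each basis element the largest *level* $\tau\in[0,3\delta]$ for which it lies in $\mathcal F^\tau$. Since $9N\delta=2$, the mean level is at least
$$\int_0^{3\delta}\Big(1-\frac{N\tau^2}{2\delta}-\frac{3\varepsilon}\delta\Big)d\tau=2\delta-9\varepsilon. \tag{13}$$

### Step 3. An auxiliary polynomial with rational coefficients

Fix an integer $m\ge d/\varepsilon^2$. Choose a sequence of $m$-tuples of solutions, each component running through a subsequence, so that (7) holds. For each tuple choose a real number $\Sigma$ so large that Step 2 applies to every block with $r_i=\lfloor\Sigma/b_i\rfloor$, and so that all $r_i\to\infty$. Then
$$r_ib_i\sim\Sigma,\qquad r_i\log H_i\sim\Sigma/\nu,\qquad n_ir_i=o(\Sigma).$$

In the tensor product of the $m$ rings $\mathcal B_i$, put $\mathbf V=V_1\otimes\dots\otimes V_m$. Let $\mathbf F$ be the $K$-span of the products of generators, one from each block, whose indices sum to at least $m(2\delta-10\varepsilon)$.

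The adapted bases give a product basis of $\mathbf V_K$. By (13) and Chebyshev's inequality, all but a proportion $1/(4m\varepsilon^2)\le1/(2d)$ of its elements lie in $\mathbf F$. So $\mathbf V_K/(\mathbf V_K\cap\mathbf F)$ has dimension at most $\frac12\dim\mathbf V$ *over $\mathbb Q$*. With (12), this gives
$$\dim_{\mathbb Q}(\mathbf V\cap\mathbf F)\ge\tfrac12\dim\mathbf V,\qquad\dim_{\mathbb Q}\mathbf F\le d\,(5/\delta)^m\dim\mathbf V.$$
Also $\log\dim\mathbf V=O(\log\Sigma)$.

Each generator has coefficients in $\mathcal O_K\otimes\Lambda_n$. Before reduction, all its conjugates have norm at most $e^{o(br)}$. Reduction takes $O(r)$ steps, each multiplying the norm by at most $\max(\|G\|,\|\Gamma\|)=e^{o(b)}$. Hence products of generators, multiplied by elements of a fixed integral basis of $K$, have integer coordinates of size $e^{o(\Sigma)}$.

Lemma 1 now gives a nonzero $P\in\mathbf V\cap\mathbf F$ with two representations:

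* **(I)** as a $\mathbb Z$-linear combination of products of basic generators;
* **(II)** as an $\mathcal O_K$-linear combination of products of generators of total index at least $m(2\delta-10\varepsilon)$.

In each, the absolute values of the coefficients sum to at most $e^{o(\Sigma)}$.

### Step 4. Nonvanishing

The tensor product of the $\mathcal B_i$ is a domain, by absolute irreducibility. It is free of bounded rank over the polynomial ring in the variables $z_i,Y^{(i)},U^{(i)}$. Let $Q\ne0$ be the norm of $P$ to that ring. It is a determinant of bounded size. By (I) it has rational coefficients, and
$$|Q|_p\le1\ \text{ for all }p,\qquad\|Q\|\le e^{o(\Sigma)},\qquad\deg^*Q=O(\Sigma).$$
Lemma 7 gives $v(Q)=o(\Sigma)$.

Expand $P$ in the local coordinates of §6, substituting $\Upsilon(t,Y)$ for $Y_0$ and $U_0(\zeta)$ for $U_0$ in each block. Since $P$ divides $Q$, this expansion is nonzero and $v(P)\le v(Q)$.

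Put $P^*=P\prod_i\lambda_i^{r_i}$. Every generator is homogeneous of degree $r$ in the $A_j$. So (I) and (II) hold for $P^*$, with each $A_j$ replaced by $X_j(\zeta)$.

Choose a nonzero coefficient $\gamma\in\mathbb Q$ of $P^*$ at a monomial of least cost. Let that monomial have degrees $j_i,j_i',j_i''$ in $t_i,\eta^{(i)},\zeta^{(i)}$. Then
$$\sum_i\big(a_ij_i+b_ij_i'+b_ij_i''\big)=o(\Sigma). \tag{14}$$

### Step 5. The two estimates

*Lower bound.* Work in one block. Consider the series whose coefficients in degrees $(j,j',j'')$ have denominators dividing
$$c^{\,j+j'}\,\Pi_{cn}(cj)\,q^{\,j''}.$$
They form a ring. By Lemma 3 and (9), this ring contains $z$, the coordinates of $Y=y_{<n}(t)+\eta$, the series $\Upsilon(t,Y)$, and all the $X_p(\zeta)$.

By (14), these denominators contribute only $e^{o(\Sigma)}$ to the denominator of $\gamma$. The only other denominators in (I) come from the factors $z^{\langle p\rangle}$ with $p<\delta nr$. They divide $\Pi_n(\lceil\delta nr\rceil)\le e^{\delta br+a}$. Therefore
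$$\log|\gamma|\ge-m\delta\Sigma-o(\Sigma). \tag{15}$$

*Upper bound.* In each block take the polydisc
$$|t|\le n^{-2},\qquad|\eta|\le e^{-b},\qquad|\zeta|\le H^{-C}.$$
On it, $Y-y(t)$ and $\Upsilon(t,Y)-y_0(t)$ are $O(e^{-b})$. By (3), (5) and (9),
$$\Big|\sum_j\Xi_j^{[n]}X_j\Big|\le e^{O(n)}\big(|\ell(x)|+He^{-b}\big)\le He^{-b+o(b)}.$$
We also have
$$|z^{\langle j\rangle}|\le4^n2^je^{-aj},\qquad|\mathfrak m|\le e^{O(r)},\qquad|X^\alpha|\le(2H)^{|\alpha|}.$$
So a generator of index $\iota$, with $X$ in place of $A$, is bounded by $H^re^{-\iota br+o(br)}$.

Apply this to (II) and use Cauchy's inequality. By (14), the radii contribute only a factor $e^{o(\Sigma)}$. We get
$$\log|\gamma|\le m\Sigma\,(1/\nu-2\delta+10\varepsilon)+o(\Sigma). \tag{16}$$

Together, (15) and (16) give $\delta\le1/\nu+10\varepsilon$. This contradicts (8) and proves Theorem A. ∎
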